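\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\hH}{\widehat{\operatorname{H}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Infinitely Many Periodic Orbits of Twisted Geodesic Flows]
{Infinitely Many Periodic Orbits of Twisted Geodesic Flows on Low Energy Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}


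\begin{abstract}
We prove that the twisted geodesic flow of a weakly exact symplectic
magnetic field on a closed manifold has infinitely many contractible
periodic orbits on every low energy level, provided that the frequencies
of the Lorentz force are pinched. This covers all almost K\"ahler metrics
and their $C^0$-small perturbations, in all dimensions and without
non-degeneracy assumptions. We obtain the same conclusion for an open and
dense set of metrics. For these systems, this confirms a conjecture of
Ginzburg and G\"urel previously known for surfaces. The proof combines
Smith theory and the loop product with an extension of Hingston's theorem
on degenerate extrema to orbits that also have elliptic directions.
\end{abstract}

\maketitle

\section{Introduction and main results}

Since the work of Arnold, \cite{Ar}, closed trajectories of a slow charge
in a symplectic magnetic field have been studied in analogy with periodic
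points of Hamiltonian diffeomorphisms. Ginzburg and G\"urel, \cite{GG1},
found one such trajectory on every low energy level for spherically
rational fields. Guided by the Conley conjecture, they predicted that in
the symplectically aspherical case every low level carries infinitely
many; see \cite[Section 1.4]{GG1} and \cite{GG2}. For surfaces this was
confirmed in \cite{GGM}. In higher dimensions the levels need not have
contact type or a global section, and all general lower bounds known to us
are finite.

Here we prove the prediction for an open and dense set of metrics which
contains all almost K\"ahler ones. The latter form the difficult case.
Their low energy dynamics is a small perturbation of a circle action, and
this perturbation can be arbitrarily degenerate.

\subsection{Periodic orbits on low energy levels}

Let $(M,\sigma)$ be a closed connected symplectic manifold of dimension
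$n=2m$. We always assume that $\sigma$ is \emph{weakly exact}:
$\sigma|_{\pi_2(M)}=0$. Given a smooth Riemannian metric $g$, define the
Lorentz force $Y$ by $g(Y\cdot,\cdot)=\sigma$. The twisted geodesic flow
is the flow of the equation $\nabla_t\dot\gamma=Y\dot\gamma$. We label its
energy levels by the speed $r$ and count periodic orbits geometrically,
ignoring iterates.

The eigenvalues of $Y$ are $\pm2\pi i a_j$, where the \emph{frequencies}
$a_1\geq\ldots\geq a_m>0$ are continuous functions on $M$. Multiplying
$\sigma$ by a constant, we normalize them so that $\max_M a_1=1$. Let us
call $g$ \emph{pinched} if
\begin{itemize}
\item[(P1)] $a_m>1/2$ everywhere, and
\item[(P2)] $\sum_j(1-a_j)<1/3$ at every point where $a_1=1$.
\end{itemize}

\begin{Theorem}
\label{thm:main}
If $g$ is pinched, then for every sufficiently small $r>0$ the twisted
geodesic flow has infinitely many contractible periodic orbits of speed
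$r$.
\end{Theorem}

\begin{Remark}
Pinching is a $C^0$-open condition. It holds for every almost K\"ahler
metric $\sigma(\cdot,J\cdot)$, since then all $a_j\equiv1$, and for its
conformal multiples by any function $f>0$ with $\max f<2\min f$. In
dimension four it holds once $a_2>2/3$. No condition on $c_1(TM)$ is
imposed.
\end{Remark}

Generic metrics need no pinching, and for them the argument is much
simpler.

\begin{Theorem}
\label{thm:generic}
Let $n\geq4$. The conclusion of Theorem \ref{thm:main} holds for all $g$
in a $C^\infty$-open and dense set of metrics.
\end{Theorem}

We do not settle the conjecture for every metric, or for general
Morse--Bott symplectic extrema; see Section \ref{sec:remarks}.

\subsection{Degenerate minima with elliptic directions}

As in the Conley conjecture, degenerate orbits require a separate theorem.
The action and generating functions are defined in Sections
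\ref{sec:conv} and \ref{sec:families}.

\begin{Theorem}
\label{thm:deg}
Let $g$ be any metric and let $r>0$ be small. Let $x$ be a contractible
periodic orbit of speed $r$, embedded in $M$ and with positive action.
Assume that the generating function of its return map has a local minimum
at $x$, and that the Floquet multipliers are $e^{\pm2\pi i\theta_j}$,
$1\leq j\leq n-1$, where
$$
\theta_j\geq0,\qquad \textstyle\sum_j\theta_j<1/3,\qquad \min_j\theta_j=0 .
$$
Then there are infinitely many contractible periodic orbits of speed $r$.
\end{Theorem}

When all $\theta_j$ vanish, $x$ is a symplectically degenerate extremum,
and results of this kind go back to Hingston, \cite{Hi1,Hi2}; see also
\cite{Gi,GHHM,Ma,BSWX}. The new point is that some $\theta_j$ may be
positive.

\subsection{Related results}

Usher, \cite{Us}, removed the topological hypotheses from the existence
theorem of \cite{GG1}. One orbit on every low level is now known to exist
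for nowhere vanishing fields, \cite{As}, and for all non-zero fields,
\cite{ABM}. For almost K\"ahler metrics, finite lower bounds in terms of
the topology of $M$ were obtained in \cite{GK,Ke}; in the weakly exact
case there are at least $3m$ orbits, \cite{RT}. For infinitely many orbits
on surfaces, see also \cite{AMMP,AB}.

\subsection{Outline of the proof and the organization of the paper}

We work with the Lagrangian action and argue by contradiction. In Section
\ref{sec:hom}, the failure of the Palais--Smale condition is offset by a
Sturm--theoretic bound on the period in terms of the index, as in
\cite{GG1,As}. If there are only finitely many orbits, the filtered
homology has bounded rank, and so the Smith inequality is an equality on
arbitrarily long action intervals. This idea is due to \c Cineli, Ginzburg
and G\"urel, \cite{CGG}, building on \cite{Sh}; a similar doubling step
appears in \cite{OA}. We apply it both to the loop space and to a circle
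bundle over it.

Section \ref{sec:gf} collects the facts about generating functions that we
need. In Section \ref{sec:nondeg} we find a short orbit $x$ which is a
local minimum and at which the equality fails for the circle bundle. If
$x$ is non-degenerate, the Chas--Sullivan product, computed at a critical
level in the manner of \cite{GH}, reproduces this failure at arbitrarily
large actions. Hence $x$ is degenerate.

Theorem \ref{thm:deg} is proved in Sections \ref{sec:nf} and
\ref{sec:deg}. Near a minimum the return map is very close to an
autonomous flow with a circle symmetry, and we combine this symmetry with
a linking argument of the type used in \cite{HZ,Hi2}. The proofs of
Theorems \ref{thm:main} and \ref{thm:generic} are completed in Section
\ref{sec:proofs}.

\section{Filtered homology of the action functional}
\label{sec:hom}

\subsection{Conventions and the low energy limit}
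\label{sec:conv}

Let $\Lambda$ be the Hilbert manifold of contractible $H^1$-loops
$\gamma\colon\R/\tau\Z\to M$ of all periods $\tau>0$. We measure speed and
area of loops by $r^{-2}g$ and $r^{-2}\sigma$, and set
$$
S(\gamma)=\int_0^\tau\big(|\dot\gamma|^2+1\big)\,dt-2\int_{D}\sigma ,
$$
where $D$ is any capping disc. The critical points of $S$ are the
contractible periodic orbits on our level; see \cite{Ab,Me}. The action is
additive under concatenation. It is invariant under rotation of loops, and
we denote by $\Delta$ the degree one operator in homology given by this
$S^1$-action.

We write $i(y)$ and $\hat\imath(y)$ for the Morse index and the mean index
of an orbit $y$. Near $y$ the problem is one of Finsler geodesics (see
Section \ref{sec:reduction}), and the local theory of \cite{Bo,GM}
applies; cf.\ \cite{AMP}. In particular,
$|i(y^k)-k\hat\imath(y)|\leq2n$, and the local homology of the critical
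circle of $y^k$ lies in degrees from $i(y^k)$ to $i(y^k)+2n$ and has rank
bounded independently of $k$.

Let $J$ be the complex structure in the polar decomposition of $Y$.
Consider the loop $\exp_q(r\xi(t))$, where
$\xi=\sum_k e^{2\pi ktJ/\tau}\xi_k$ is a loop in $T_qM$, and decompose
$\xi_k=\sum_j\xi_{kj}$ along the eigenplanes of $Y$. The action of this
loop extends smoothly to $r=0$, where it equals
\begin{equation}
\label{eq:S0}
S_0(q,\xi,\tau)=\tau+4\pi^2\sum_{k,j}k\big(k/\tau-a_j(q)\big)|\xi_{kj}|_g^2 .
\end{equation}
With $\xi_0=0$, the variables $(q,\xi,\tau)$ are coordinates on the space
of short loops. As $r\to0$, orbits $y$ of bounded period converge, along a
subsequence, to a critical point $(q,\xi,\tau)$ of $S_0$. There
$\xi\neq0$, and only the modes with $k=\tau a_j(q)$ are present. Thus
$S(y)\to\tau$. The Hessian of $S_0$ in $(\xi,\tau)$ is negative on the
modes with $0<k<\tau a_j$ and in one further direction, in the plane
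spanned by $\xi$ and $\p_\tau$. Hence, for small $r$,
\begin{equation}
\label{eq:index}
0\leq i(y)-1-2\sum_j\big(\lceil\tau a_j(q)\rceil-1\big)\leq 2n .
\end{equation}
Applying this to the iterates of $y$ gives
$\hat\imath(y)\to2\tau\sum_ja_j(q)$.

Fix $\tau_*>1/\min a_m$. For small $r$, \emph{every periodic orbit of
speed at most $r$ and period $\tau$ has fixed-period index at least
$\lfloor\tau/\tau_*\rfloor$}. Indeed, on each time interval of length
$\tau_*$, the field $(e^{2\pi tJ/\tau_*}-1)v$ in a parallel frame vanishes
at the ends and has negative second variation by \eqref{eq:S0}. We call
this the Sturm bound.

\subsection{Definition of the homology}

From now on $r$ is small, and we assume that
\begin{itemize}
\item[(F)] there are only finitely many contractible periodic orbits of
speed $r$.
\end{itemize}
Then the set $\CS$ of critical values of $S$ is discrete, and every
non-zero level contains finitely many critical circles. The positive part
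of $\CS$ consists of the multiples of finitely many numbers $A_i>0$.

A \emph{penalty of order $R$} is a smooth convex function $\varphi(\tau)$
which vanishes for $\tau\leq R$ and has constant slope at least $2$ for
large $\tau$. Set $S_\varphi=S-\varphi(\tau)$. This functional is
subadditive under concatenation. Let
$$
\HH^{(a,\,b)}_*=\HH_*\big(\{S_\varphi<b\},\{S_\varphi<a\}\big).
$$
The end-points are always taken outside $\CS$. The coefficients are
$\Z_2$, except in Section \ref{sec:deg} where they are rational.

\begin{Lemma}
\label{lem:morse}
Let $0\notin[a,b]$. In any given degree, and for large $R$, the space
$\HH^{(a,\,b)}_*$ is independent of $\varphi$. It vanishes if
$(a,b)\cap\CS=\emptyset$. If $(a,b)\cap\CS=\{c\}$, it is the direct sum of
the local homology spaces of the critical circles with action $c$.
\end{Lemma}

\begin{proof}
We have
$\p_\tau S_\varphi=1-\varphi'(\tau)-\tau^{-1}\int|\dot\gamma|^2dt$. Where
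$\p_\tau S_\varphi\geq-1/2$, the period is bounded and
$\int|\dot\gamma|^2dt\leq2\tau$, so that $S_\varphi\to0$ as $\tau\to0$.
Thus, away from the zero level, descending trajectories do not approach
$\tau=0$, and Palais--Smale sequences have periods in a compact subset of
$(0,\infty)$. Such sequences have convergent subsequences; see
\cite{Ab,Me}.

A critical point with $\tau\geq R$ is either a constant loop, with value
at least $R$, or an orbit of speed at most $r$, with index at least
$\lfloor R/\tau_*\rfloor$. After a small perturbation near these points
(see \cite{Ch}), they contribute only cells of large dimension. This
proves the last two assertions. For $\varphi_1\leq\varphi_2$, the
inclusion of sublevel sets is the identity on local homology, and hence an
isomorphism by the five lemma. Any two penalties are dominated by their
sum.
\end{proof}

When $0\notin[a,b]$, we use the notation $\HH^{(a,\,b)}$ for this stable
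value, summed over all degrees. It is finite-dimensional.

\begin{Lemma}
\label{lem:bars}
The map $\HH^{(a,\,b)}\to\HH^{(a+C,\,b+C)}$ vanishes for
$C\geq\nu\tau_*+1$, where $\nu$ depends only on $M$. Consequently,
$\dim\HH^{(a,\,b)}$ is bounded over all $0<a<b$.
\end{Lemma}

\begin{proof}
Pick vector fields $v_1,\ldots,v_\nu$ without common zeros. Let
$\lambda_q$ be the concatenation of the $\tau_*$-periodic loops
$\exp_q\big(r\rho(e^{2\pi tJ/\tau_*}-1)v_i(q)\big)$. By \eqref{eq:S0},
$S(\lambda_q)<-1$ when $\rho$ is large and $r$ is small. Shrinking first
$\rho$ and then the period to zero, we contract $\lambda_q$ through loops
based at $q$ with action less than $C$. Thus the map
$\gamma\mapsto\gamma\#\lambda_{\gamma(0)}$ lowers $S_\varphi$ by at least
one, and it is homotopic to the identity through maps that raise
$S_\varphi$ by less than $C$. Its iterates have the latter property too,
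and a high iterate sends $\{S_\varphi<b\}$ into $\{S_\varphi<a\}$.

Factoring the zero map through $\HH^{(a,\,b+C)}$, we get
$\dim\HH^{(a,\,b)}\leq\dim\HH^{(a,\,a+C)}+\dim\HH^{(b,\,b+C)}$. The right
hand side is bounded by (F) and Lemma \ref{lem:morse}.
\end{proof}

\subsection{The equality case of the Smith inequality}

Since $\sigma$ is weakly exact and not exact, the quotient of
$\HH_2(M;\Z)$ by the spherical classes maps onto $\Z$. Hence there is a
class $e\in\HH^2(M;\Z)$ which vanishes on $\pi_2(M)$ and takes the value
one on some 2-cycle. Fix a principal circle bundle over $M$ with Euler
class $e$ and a connection. Let $\widehat\Lambda\to\Lambda$ be its
pull-back by $\gamma\mapsto\gamma(0)$, and let $\hH^{(a,\,b)}$ be the
homology of the preimages of the sublevel sets. We have the Gysin sequence
$$
\HH^{(a,\,b)}_{*+2}\xrightarrow{\ e\cap\ }\HH^{(a,\,b)}_*
\xrightarrow{\ \mathfrak t\ }\hH^{(a,\,b)}_{*+1}
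\longrightarrow\HH^{(a,\,b)}_{*+1}.
$$

The $S^1$-action lifts to $\widehat\Lambda$. Namely, the holonomy along
$\gamma$ is $e^{ih(\gamma)}$, where $h$ is given by integrating the
curvature over a capping disc; it is well defined since
$e|_{\pi_2(M)}=0$. Let $s\in\R/\Z$ act by parallel transport along
$\gamma|_{[0,s\tau]}$ followed by $e^{-ish(\gamma)}$. Then $\mathfrak t$
commutes with $\Delta$, and $s=1/2$ acts trivially on the fibers over
doubly covered loops.

\begin{Proposition}
\label{prop:smith}
There are arbitrarily long intervals $I_1<I_2$ in $(0,\infty)$ such that
$\Delta=0$ on $\HH^{(a,\,b)}$ and on $\hH^{(a,\,b)}$ for all $a\in I_1$
and $b\in I_2$.
\end{Proposition}

\begin{proof}
Consider the subgroup $\Z_2\subset S^1$. Its fixed point set in the pair
defining $\HH^{(2a,\,2b)}$ is the pair defining $\HH^{(a,\,b)}$, for the
penalty $\varphi(2\tau)/2$. The inclusion of the fixed point set induces
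an isomorphism in $\Z_2$-equivariant homology in any sufficiently large
degree $D$, once $R$ is large compared to $D$. For a single critical
level, this is the classical localization theorem, because the equivariant
splitting lemma of \cite{GM} reduces the local homology to finite
dimensions. The general case follows from the five lemma.

The Borel spectral sequence of $\Z_2$ is pulled back from that of $S^1$.
Thus its $E^2$-term has dimension $\dim\HH^{(2a,\,2b)}$ in total degree
$D$, and $d^2=\Delta$. Therefore,
$$
\dim\HH^{(a,\,b)}\leq\dim\HH^{(2a,\,2b)}
-2\operatorname{rk}\Delta|_{\HH^{(2a,\,2b)}} .
$$
The same argument applies to $\hH$. By Lemma \ref{lem:bars}, the integer
$\dim\HH^{(a,\,b)}+\dim\hH^{(a,\,b)}$ is bounded. It is locally constant,
so it attains its maximum on a product of two open intervals. Multiplying
these intervals by a large power of two, we obtain $I_1$ and $I_2$.
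\end{proof}

\section{Generating functions}
\label{sec:gf}

\subsection{Generating families}
\label{sec:families}

Let $\psi$ be a germ of a symplectomorphism of $(T^*\R^d,0)$. A
\emph{generating family} of $\psi$ is a germ $W(u,u',\zeta)$, with
$W(0)=0$ and $\p_\zeta W$ a submersion, such that $\psi$ maps
$(u,-\p_uW)$ to $(u',\p_{u'}W)$ along $\p_\zeta W=0$. The sum of two
families, with the intermediate point as an auxiliary variable, generates
the composition. We will use H\"ormander's theorem (see
\cite[\S19]{AGV}): \emph{two generating families of the same germ become
equal after adding non-degenerate quadratic forms in new auxiliary
variables and making a change of auxiliary variables depending on
$(u,u')$.} The \emph{cyclic sums}
$$
W_k=\sum_{i\in\Z_k}W(u_i,u_{i+1},\zeta_i)
$$
are defined on $O^k$, where $O$ is a neighborhood of the origin in the
$(u,\zeta)$-space. They are $\Z_k$-invariant.

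If $-1$ is not an eigenvalue of $d\psi(0)$, then $\psi$ has a unique
family of the form
\begin{equation}
\label{eq:mid}
y\cdot(u'-u)+F(p),\qquad p=\big((u+u')/2,\,y\big).
\end{equation}
We call $F$ \emph{the generating function} of $\psi$. With
$J_0(u,y)=(-y,u)$, the map $\psi$ sends $p-\frac12J_0\nabla F(p)$ to
$p+\frac12J_0\nabla F(p)$. The cyclic sum of \eqref{eq:mid} is
$Q_k+\sum F(p_i)$, where $Q_k=\sum y_i\cdot(u_{i+1}-u_i)$ has index
$(k-1)d$. For odd $k$ the points $p_i$ are independent coordinates, and
$Q_k$ is the symplectic area of the unique polygon whose sides have
midpoints $p_i$. Hence $Q_k$ is invariant under linear symplectic maps.

We set $X_G=J_0\nabla G$ and denote the flow of $X_G$ by $\phi_G^t$. Let
$F_G$ be the generating function of $\phi^1_G$, normalized by the action.
The Hamilton--Jacobi formula reads
\begin{equation}
\label{eq:HJ}
\p_sF_{G_s}(p)=\int_0^1\p_sG_s\,dt ,
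\end{equation}
where the integral is taken along the trajectory whose ends have midpoint
$p$.

\subsection{The action near an orbit}
\label{sec:reduction}

Let $x$ be an embedded orbit with action $A$, and set $d=n-1$. (For other
orbits one uses an immersed tube.) On a thin tube around $x$ we have
$\sigma=d\vartheta$, where $\vartheta$ vanishes along $x$. Then
$|v|-\vartheta(v)$ is a Finsler metric. Denoting its length functional by
$\mathcal L$, we have
\begin{equation}
\label{eq:finsler}
S(\gamma)=\int(|\dot\gamma|-1)^2dt+2\mathcal L(\gamma)+k\cdot\mathit{const}
\end{equation}
for loops winding $k$ times around the tube. Cut $x$ by transverse discs
into $l_0$ arcs of a small length $h$. Twice the length of the broken
geodesic with vertices on the consecutive discs is, up to a constant, a
generating family $W$ of the return map $\psi$. Let
$\iota\colon O^k\to\Lambda$ send a sequence of vertices to the closed
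broken geodesic with unit speed. Then $S\circ\iota=kA+W_k$. This is the
classical reduction: $W_k$ has the same index and the same degenerate part
at the origin as $S$ has on a slice at $x^k$.

Assume that $\psi$ has a generating function $F$. By H\"ormander's
theorem, $W_k$ and $Q_k+\sum F(p_i)$ have the same degenerate part, and
their indices differ by $k\kappa$ for some integer $\kappa$. Here
$\kappa+d$ is the index of the non-degenerate form $D^2W(0)|_{u+u'=0}$.
Hence $\kappa$ is constant under deformations in which $-1$ is never a
multiplier.

If $D^2F(0)>0$, the multipliers are $e^{\pm2\pi i\theta_j}$ with
$0<\theta_j<1/2$. For odd $k$ such that $k\theta_j\notin\Z$ for all $j$,
the orbit $x^k$ is non-degenerate and
\begin{equation}
\label{eq:iter}
i(x^k)=k\kappa+(k-1)d-2\sum_j\lfloor k\theta_j\rfloor .
\end{equation}
To see this, replace $F$ by $sF$ with $0<s\leq1$. The Hessian strictly
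increases with $s$, and its kernel is the fixed space of the $k$th power
of the corresponding linear map.

\section{The non-degenerate case}
\label{sec:nondeg}

In this section $g$ is pinched.

\subsection{A short orbit}

\begin{Proposition}
\label{prop:short}
Let $r$ be small and satisfy {\rm(F)}. Then there is an embedded
contractible orbit $x$, with action $A>0$, such that:
\begin{itemize}
\item[(i)] $i(x^2)=n+1$ and $\kappa=1$, the generating function $F$ has a
local minimum, and $\sum\theta_j<1/3$.
\item[(ii)] For some penalties of arbitrarily large order, all small
$\eps>0$ and all $L\geq1$, there is a class
$\mathsf z\in\HH_{n+1}^{(2A-2\eps,\,2A+\eps)}$ with a non-zero component
at $x^2$ such that $\p\mathsf z\in\HH_n^{(-L,\,2A-2\eps)}$ lies in the
image of $e\cap$.
\end{itemize}
\end{Proposition}

\begin{proof}
By (P1), we can choose $\tau_*<\tau_1<\tau_2<2$. None of the numbers
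$k/a_j(q)$ lies in $[\tau_*,2)$. Hence, for small $r$, no orbit of speed
at most $r$ has period in $[\tau_*,\tau_2]$. Orbits of index at most $n+3$
have bounded period by the Sturm bound, so their actions are close to
their periods and are positive. By Lemma \ref{lem:morse}, it is therefore
enough to treat $L=1$. We take $\varphi$ with $\varphi'\leq2$.

For $v\in T_qM$, let $\Theta(v,\tau)$ be the loop
$\exp_q(re^{2\pi tJ/\tau}v)$. By \eqref{eq:S0}, there is $c_0>0$ such that
$S(\Theta(v,\tau))\leq\tau-c_0|v|^2$ for $\tau_*\leq\tau\leq6$, bounded
$v$ and small $r$. Fix $\rho$ with $c_0\rho^2>7$. Restricting
$\Theta(\cdot,\tau_*)$ to the disc bundle of radius $\rho$ and using the
Thom isomorphism, we obtain maps
$$
\HH_*(M)\to\HH_{*+n}^{(-1,\,t)},\qquad t>\tau_*,
$$
which commute with $e\cap$. Let $\mathsf p$ be the image of the class of a
point. By the choice of $e$, the class $\mathsf p$ lies in the image of
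$e\cap$.

We claim that $\mathsf p\neq0$ for $t=\tau_1$. Let $\varphi_0\geq\varphi$
be a penalty of order $\tau_1$ with $\varphi_0''>0$ on $(\tau_1,\tau_2)$
and with slope $2$ after $\tau_2$. The only critical points of
$S_{\varphi_0}$ with value at least $\tau_1$ are the constant loops with
$\varphi_0'(\tau)=1$. They form a Morse--Bott manifold of index $n+1$.
Thus $\HH_{n+1}(\Lambda,\{S_{\varphi_0}<\tau_1\})=\Z_2$ is generated by
the cell
$$
\{\Theta(v,\tau)\mid v\in T_qM,\ |v|\leq\rho,\ \tau_*\leq\tau\leq6\}.
$$
Its boundary represents $\mathsf p$ modulo $\{S_{\varphi_0}<-1\}$. If
$\mathsf p$ vanished, this generator would come from
$\HH_{n+1}(\Lambda,\{S_{\varphi_0}<-1\})$. However, slowing loops down,
i.e., increasing $\tau$, pushes any compact set into
$\{S_{\varphi_0}<-1\}$ and raises $S_{\varphi_0}$ by less than $2$ on the
way. As $\tau_1>1$, the map between these two spaces is zero. This proves
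the claim.

On the other hand, take $q$ with $a_1(q)=1$ and $\tau$ slightly greater
than $2$. The quadratic part of $S_0$ is then negative definite on the
span of all first modes and one second mode. A large half-ball in this
span shows that $\mathsf p=0$ for $t>\tau$, when $r$ is small.

Hence $\mathsf p$ dies at a critical value $c\in[\tau_1,2+o(1)]$, and
$\mathsf p=\p\mathsf z$ for some non-zero
$\mathsf z\in\HH_{n+1}^{(c-2\eps,\,c+\eps)}$. Let $y$ be an orbit at which
$\mathsf z$ has a non-zero component. By (F), the same $y$ occurs for
penalties of arbitrarily large order. As $i(y)\leq n+1$, the period of $y$
is bounded, and every limit of $y$ as $r\to0$ has period $2$. By (P1),
this limit is a doubly covered round circle at a point $q$ with
$a_1(q)=1$.

In the coordinates $\exp_q(r\,\cdot)$ the flow converges to the flow of a
constant field on a Euclidean space. The simple circle there has
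multipliers $1$ and $e^{\pm2\pi ia_j(q)}$, and none of them is $-1$. Thus,
for the return map $\psi$ along this circle and small $r$, the map
$\id+\psi$ is injective on a fixed neighborhood. If $\psi^2(p)=p$, this
map takes the same value at $p$ and $\psi(p)$, so that $\psi(p)=p$. We
conclude that $y=x^2$, where $x$ is embedded and close to the circle. This
proves (ii).

By \eqref{eq:index}, $i(x^2)=n+1$. As the local homology is non-zero in
this lowest degree, the degenerate part of $S$ at $x^2$ has a local
minimum. The Hessian at $x^2$ splits into the Hessian at $x$ and a form on
anti-periodic fields. By \eqref{eq:S0}, the latter is non-degenerate and
has index $n$. Hence $i(x)=1$, and $x$ and $x^2$ have the same nullity and
the same degenerate part, \cite{GM}. Finally, deform the constant field
within $1/2<a_j\leq1$ until all $a_j=1$. Then $\psi=\id$, $F=0$ and the
circle has index one, so that $\kappa=1$. Therefore $D^2F(0)$ has index
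$i(x)-\kappa=0$, and $F$ has a local minimum. The bound on $\sum\theta_j$
follows from (P2).
\end{proof}

\subsection{The loop product}

\begin{Proposition}
\label{prop:nondeg}
The orbit $x$ from Proposition \ref{prop:short} is degenerate.
\end{Proposition}

\begin{proof}
Assume that all $\theta_j>0$. The even integers $k$ such that
$\operatorname{dist}(k\theta_j,\Z)<\theta_j$ for all $j$ form a set with
bounded gaps. For such $k$ the orbits $x^{k\pm1}$ and $x^2$ are
non-degenerate, and by \eqref{eq:iter}
\begin{equation}
\label{eq:two}
i(x^{k+1})=i(x^{k-1})+2 .
\end{equation}
Denote by $\check x^j$ and $\hat x^j$ the generators of the local homology
of $x^j$ in degrees $i(x^j)$ and $i(x^j)+1$. They are represented by a
fiber and by the total space of the negative disc bundle over the critical
circle. For odd $j$, we have $\Delta\check x^j=\hat x^j$.

Take $I_1$ and $I_2$ from Proposition \ref{prop:smith}, long enough.
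Choose $k$ so that $c_-=(k-1)A$ and $c_+=(k+1)A$ are interior points of
$I_2$. Choose $a$ so that $a$ and $a'=a+2A+\eps$ lie in $I_1$, where
$\eps$ is small. Since $\p\hat x^{k-1}=\Delta\p\check x^{k-1}=0$ in
$\HH^{(a,\,c_--3\eps)}$, the class $\hat x^{k-1}$ lifts to a class
$\mathsf u\in\HH^{(a,\,c_-+\eps)}$.

The Chas--Sullivan product, \cite{CS,GH}, intersects a product of cycles
with the codimension $n$ submanifold $\{\gamma_1(0)=\gamma_2(0)\}$ and
then concatenates. By the subadditivity of $S_\varphi$, it gives a class
$\mathsf u\cdot\mathsf z\in\HH^{(c_+-\eps,\,c_++2\eps)}$. Write
$\p\mathsf z=e\cap\mathsf v$, with $L$ large. Then
$$
\p(\mathsf u\cdot\mathsf z)=\mathsf u\cdot\p\mathsf z
=e\cap(\mathsf u\cdot\mathsf v)\quad\text{in }\HH^{(a',\,c_+-\eps)} .
$$
Hence $\mathfrak t(\mathsf u\cdot\mathsf z)$ has zero boundary and lifts
to $\hH^{(a',\,c_++2\eps)}$, where $\Delta=0$. Thus
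$\mathfrak t\Delta(\mathsf u\cdot\mathsf z)=0$. The map $\mathfrak t$ is
injective on local homology, since $e$ vanishes near a circle. It follows
that $\Delta(\mathsf u\cdot\mathsf z)=0$.

We obtain a contradiction by showing that the component of
$\mathsf u\cdot\mathsf z$ at $x^{k+1}$ is $\check x^{k+1}$. The degrees
agree by \eqref{eq:two}, and the coefficient is the intersection number
with the positive disc bundle of $x^{k+1}$, on which $S\geq c_+$.
Represent $\mathsf u$, modulo lower action, by the negative disc bundle of
$x^{k-1}$. Represent each component of $\mathsf z$ by a cycle that lies in
$\{S<2A\}$ outside its critical circle, using a negative disc at $x^2$.
Then an intersection can occur only at a concatenation of two critical
loops which is a rotation of $x^{k+1}$. There is exactly one such point,
$x^{k-1}\#x^2$.

Let $T$ be the space of pairs $(\xi_1,\xi_2)$ tangent to the two cycles at
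this point and such that $\xi_1(0)=\xi_2(0)$. Then
$$
\dim T\geq\big(i(x^{k-1})+1\big)+(n+1)-n=i(x^{k+1}).
$$
The sum of the two Hessians is non-positive on $T$. Its null vectors have
the form $(s\dot x,0)$, and the matching condition forces $s=0$. The
concatenated loop has no corner, so concatenation is differentiable at
this point. It embeds $T$ as a negative definite subspace for the Hessian
at $x^{k+1}$. Hence $\dim T=i(x^{k+1})$. Thus the matching condition is
transverse, $T$ is a maximal negative subspace, and the intersection
number is one.
\end{proof}

\section{A normal form near a minimum}
\label{sec:nf}

The next proposition is a variant of the Birkhoff normal form. The error
is measured by the Hamiltonian rather than by the distance to the origin,
which makes it applicable to infinitely degenerate minima.

\begin{Proposition}
\label{prop:nf}
Let the generating function $F$ of $\psi$ have an isolated critical point
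and a local minimum at the origin, and let $0\leq\theta_j<1/3$ for all
$j$. Then there exist
\begin{itemize}
\item symplectic coordinates $(w,z)\in V_0\oplus V_1$, where $V_0$ is the
generalized eigenspace of $d\psi(0)$ with eigenvalue one,
\item a unitary circle action with fixed point set $V_0$, and
\item an invariant germ $H$, with $H(0)=0$ and $H>0$ elsewhere, whose
linearized flow has eigenvalues $e^{\pm2\pi it\theta_j}$,
\end{itemize}
such that $(\phi_H^1)^{-1}\psi$ is generated by a time-dependent
Hamiltonian in the fourth power of the Jacobian ideal of $H$.
\end{Proposition}

Note that $|\nabla H|^2=O(H)$, since $H\geq0$. Thus the latter Hamiltonian
is $O(H^2)$.

\begin{proof}
In the ring of smooth germs, let $\fm$ be the maximal ideal and let $\CI$
be generated by the components of $\psi-\id$. The ideal $\CI$ is
independent of coordinates and is equal to the Jacobian ideal of $F$.
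Write $\psi\sim_j\psi'$ if the two maps differ by the time-one map of a
Hamiltonian in $\CI^j$. By the Hamilton--Jacobi formula, $\psi\sim_3\psi'$
when their generating functions agree modulo $\CI^3$.

The flow of a vector field with components in $\CI$ acts on the finitely
generated module $\CI^3/\CI^4$ by module automorphisms. It acts trivially
if the components are in $\CI^2$. Consequently, two Hamiltonians in
$\CI^3$ whose time averages agree modulo $\CI^4$ generate
$\sim_4$-equivalent maps.

\emph{Step 1: there is an autonomous $H$ with $\phi_H^1\sim_3\psi$.}
Define $\eta$ by
$2\operatorname{artanh}(\lambda/2)=\lambda+\lambda^2\eta(\lambda)$. This
function is odd and holomorphic near the imaginary axis, which contains
the spectrum of $J_0D^2F(0)$. Set
$$
H=F+\tfrac12\langle B\nabla F,\nabla F\rangle,\qquad
B(p)=\eta\big(J_0D^2F(p)\big)J_0 .
$$
If $F$ is a polynomial of degree two, then
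$J_0D^2H=2\operatorname{artanh}(J_0D^2F/2)$ and $F_H=F$. This is the
Cayley transform when $D^2F$ is invertible, and follows by continuity
otherwise.

In general, fix $p$ and add a linear function to $F$ so that
$\nabla F(p)$ becomes an arbitrary small vector $v$. The trajectory that
determines $F_H(p)$ stays within $O(|v|)$ of $p$. There $H$ agrees, up to
$O(|v|^3)$, with the function built from the quadratic Taylor polynomial
of $F$ at $p$. Thus $F_H(p)-F(p)$ is a smooth function of $(p,v)$ of order
$O(|v|^3)$. By Taylor's formula in $v$, we get $F_H-F\in\CI^3$.

The matrices $1+sD^2F(0)B(0)$, $0\leq s\leq1$, are invertible, because
$\arctan(t)/t>0$. Hence all functions $F+s(H-F)$ have Jacobian ideal
$\CI$. As $H-F\in\CI^2$, Moser's method shows that they differ by changes
of variables. In particular, $H>0$ away from the origin. Neither property
is affected when an element of $\CI^3$ is added to $H$.

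\emph{Step 2: we can achieve $\phi_H^1\sim_4\psi$.} Adding $G\in\CI^3$ to
$H$ composes $\phi_H^1$ with the map generated by $G\circ\phi_H^t$. So it
suffices to show that $G\mapsto\int_0^1G\circ\phi_H^t\,dt$ is onto on
$\CI^3/\CI^4$. On $\CI^3/\fm\CI^3$, the derivation $X_H$ has eigenvalues
of the form $2\pi i(\pm\theta_a\pm\theta_b\pm\theta_c)$, with absolute
value less than $2\pi$. Hence the average is invertible on this space, and
Nakayama's lemma applies.

\emph{Step 3: invariance modulo $\CI^3$.} Let $P(p)$ be the spectral
projection of $DX_H(p)$ for the eigenvalues near the non-zero eigenvalues
of $DX_H(0)$. Set $\xi=P(0)PX_H$. Then $\{\xi=0\}=\{PX_H=0\}$ is a
symplectic submanifold tangent to $V_0$. Since $P$ commutes with $DX_H$,
the components of the derivative $X_H\xi$ lie in $(\xi)+\CI^2$. Choose
symplectic coordinates $(w,z)$ in which this submanifold is $z=0$. Then
$(z)=(\xi)\subset\CI$ and $\p_zH(w,0)\in\CI^2$. Hence $\CI$ is generated
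by $z$ and $\p_wH(w,0)$, and
$$
H\equiv H(w,0)+q_w(z)\pmod{\CI^3},
$$
where $q_w$ is a positive definite quadratic form.

There is a smooth family of linear symplectic maps of $V_1$ which makes
$q_w$ Hermitian and block-diagonal, with one block for each distinct
non-zero $\theta_j$. We realize this family by the flow of a Hamiltonian
quadratic in $z$; this preserves the above form of $H$. Choose positive
integers $n_j$ that satisfy all homogeneous rational linear relations
satisfied by the non-zero $\theta_j$. Let the circle act on $z$ with
weights $n_j$. Then $H(w,0)+q_w(z)$ is invariant.

\emph{Step 4: invariance modulo $\CI^4$.} The space $\CI^3/\fm\CI^3$ is
spanned by cubic monomials in $\p_wH(w,0)$, $z$ and $\bar z$. Modulo
$\fm\CI$, the derivation $X_H$ is nilpotent on the first group of
generators and diagonal on the others. By the choice of the weights, every
non-invariant monomial lies in a generalized eigenspace with non-zero
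eigenvalue. By Nakayama's lemma, $\CI^3/\CI^4$ is the sum of the image of
$X_H$ and the classes of invariant functions. Thus a change of coordinates
generated by some $G\in\CI^3$ makes $H$ invariant modulo $\CI^4$. It
remains to drop the term in $\CI^4$.
\end{proof}

\section{The degenerate case: proof of Theorem \ref{thm:deg}}
\label{sec:deg}

Let $x$ be as in the theorem, with action $A$ and return map $\psi$, and
assume (F). Then $x$ is isolated and Proposition \ref{prop:nf} applies,
with $V_0\neq0$. All homology in this section is rational.

\subsection{From the loop space to generating families}

For a function $\Phi$ on an open set $\Omega$, an interval $I=(t_0,t_1)$
and a closed set $B\subset\Omega$, consider the natural map from
$$
\HH^I(\Phi,\Omega)=\HH_*\big(\{\Phi<t_1\},\{\Phi<t_0\}\big)
$$
to
$$
\HH^I(\Phi\,|\,B)=\HH_*\big(\{\Phi<t_1\},
\{\Phi<t_0\}\cup(\{\Phi<t_1\}\smallsetminus B)\big).
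$$
By excision, the target does not depend on $\Omega$. Call $I$
\emph{$k$-free} if $kA+\bar I\subset(0,\infty)\smallsetminus\CS$.

\begin{Lemma}
\label{lem:transfer}
Every generating family $W$ of $\psi$, in any symplectic coordinates, has
the following property. There exist $O$ and $\beta_0>0$ such that for
every odd $k$, every $k$-free $I$ of length at most $\beta_0$ and every
compact $B\subset O^k$, the map $\HH^I(W_k,O^k)\to\HH^I(W_k\,|\,B)$
vanishes on $\Z_k$-invariant classes.
\end{Lemma}

\begin{proof}
The property passes to smaller $O$, and it is enough to consider invariant
sets $B$.

We start with the family from Section \ref{sec:reduction}. Fix small
neighborhoods $O\Subset O'$. Let $\gamma$ wind $k$ times around the tube,
and cut it into $kl_0$ pieces of equal duration. If each piece is shorter
than $2h$, replace it by the minimizing Finsler geodesic with the same
ends. Let $\CU\subset\Lambda$ be the open set of those $\gamma$ for which
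the sides of the resulting polygon are non-constant and positively
transverse to the cross-sections of the tube, and the crossing points with
the discs lie in $(O')^k$. These points define a continuous map
$\pi\colon\CU\to(O')^k/\Z_k$. By \eqref{eq:finsler}, the difference
$$
\delta(\gamma)=S(\gamma)-kA-W_k(\pi\gamma)
$$
is a sum of non-negative terms. They are $\int(|\dot\gamma|-1)^2dt$ and
twice the savings in length on each piece, first from $\gamma$ to the
polygon and then from the polygon to the broken geodesic through
$\pi\gamma$.

Suppose that $\pi\gamma\in O^k/\Z_k$ and $\delta(\gamma)\leq\beta_0$, with
$O$ and $\beta_0$ small. Then the length and the period of $\gamma$,
divided by $kl_0$, are close to $h$. Hence so are the lengths of all
pieces and of all sides. Between consecutive discs the polygon is almost
minimizing, so it lies in a very thin tube, and so does $\gamma$. Its
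sides are then $C^1$-close to $x$. Thus the conditions defining $\CU$ hold
with a margin independent of $k$. It follows that
$$
Z=\{\gamma\in\CU\mid S(\gamma)<kA+t_1,\ \pi\gamma\in B/\Z_k,\
W_k(\pi\gamma)\geq t_0\}
$$
is closed in $\{S_\varphi<kA+t_1\}$ when the penalty has large order. It
is disjoint from $\{S_\varphi<kA+t_0\}$. Excising the complement of $\CU$
and applying $\pi$, we obtain the second arrow in
$$
\HH^I(W_k,O^k)\xrightarrow{\ \iota_*\ }\HH^{kA+I}
\longrightarrow\HH^I(W_k\,|\,B/\Z_k).
$$
Gradually straightening the pieces gives a homotopy from the quotient map
to $\pi\iota$, during which $W_k$ never exceeds its initial value. The
middle space is zero by Lemma \ref{lem:morse}, and the quotient map is
injective on invariant rational classes. This proves the property for this
family.

A change of auxiliary variables changes $W_k$ by an equivariant
diffeomorphism, uniformly in $k$, and so preserves the property. Next, let
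$\Phi'=\Phi\pm|\zeta|^2$, where $\Phi=W_k$ and $\zeta\in\R^k$. We claim
that $\Phi'$ has the property if and only if $\Phi$ has it. For small
$\beta_0$, the ball $D=\{|\zeta|^2\leq\beta_0\}$ lies in any given product
neighborhood, for all $k$.

For the positive sign, the projection identifies the two sources. It
induces a map $\HH^I(\Phi'\,|\,B\times D)\to\HH^I(\Phi\,|\,B)$, and the
zero section induces a map
$\HH^I(\Phi\,|\,B)\to\HH^I(\Phi'\,|\,B\times\R^k)$. These give the two
implications. For the negative sign, the product with $D$ gives Thom
isomorphisms
$$
\HH^I(\Phi,\Omega)\cong\HH^I(\Phi',\Omega\times\R^k),\quad
\HH^I(\Phi\,|\,B)\cong\HH^I(\Phi'\,|\,B\times\R^k)
\cong\HH^I(\Phi'\,|\,B\times0).
$$
They are equivariant, since $k$ is odd, and again give both implications.

By H\"ormander's theorem, all generating families of $\psi$ have the
property. Finally, let $\psi=\chi\psi'\chi^{-1}$. Composing families of
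$\chi^{-1}$, $\psi'$ and $\chi$ gives a family of $\psi$. Composing them
in a cyclically shifted order gives a family of $\psi'$ with the same
cyclic sums.
\end{proof}

\subsection{The model}

Extend $H$ to an invariant function on $\R^{2d}$, positive away from the
origin and constant at infinity. Fix an odd $l$ so large that $H/l$ is
$C^2$-small. By Proposition \ref{prop:nf} and \eqref{eq:HJ}, $\psi$ is a
composition of $l$ maps, of which one has generating function
$F_{H/l}+O(H^2)$ and the others have $F_{H/l}$. From now on, $W$ is the
resulting generating family of $\psi$.

Let $b>0$ be a small number, to be chosen later. Take a radial function
$E\geq0$ which vanishes near the origin and satisfies
$E\geq\frac{3\pi}2|p|^2-b/2$, with equality at infinity. For $s\geq0$ and
odd $N$ such that $(sH+E)/N$ has small second derivatives, set
$$
\Phi_s^N=Q_N+\sum_{i\in\Z_N}F_{(sH+E)/N}(p_i)\quad\text{on }(\R^{2d})^N .
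$$
This function is invariant under $\Z_N$ and under the circle action, and
it increases with $s$. The flow at infinity is the rotation by $3\pi$.
Hence $\Phi_s^N$ differs from a non-degenerate quadratic form by a bounded
function with bounded gradient. Its critical values are the actions of
one-periodic orbits of $sH+E$. Below, the ends of $I$ are regular values,
so that $\HH^I(\Phi_s^N)$ is finite-dimensional.

\begin{Lemma}
\label{lem:model}
For $s\geq s'$, the rank of $\HH^I(\Phi^N_s)\to\HH^I(\Phi^N_{s'})$ is
independent of $N$. The group $\Z_N$ acts trivially on $\HH^I(\Phi_s^N)$.
\end{Lemma}

\begin{proof}
Let $N'$ be odd. Divide the $NN'$ time steps in $\Phi_s^{NN'}$ into $N$
blocks. Deform their durations, in the same way in each block, to
$(1/N,0,\ldots,0)$. The critical values, the non-degeneracy at infinity,
the monotonicity in $s$ and the $\Z_N$-symmetry persist. Hence so do the
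homology, the maps and the $\Z_N$-action. At the end, the midpoints of the
steps of zero duration enter only through $Q_{NN'}$. Completing the square
gives $\Phi_s^N$ plus a fixed non-degenerate quadratic form. This proves
the first assertion.

It also shows that, for every odd $N'$, the generator of $\Z_N$ acts as
the $N'$th power of an automorphism of odd order. The finite orders of
automorphisms of a given finite-dimensional rational vector space are
bounded. Taking $N'$ divisible by all odd ones proves the second
assertion.
\end{proof}

\begin{Lemma}
\label{lem:zero}
There is $\eps_0>0$, independent of $E$, and there is $k_0$ such that the
following holds for all large $K$. If $k\in[k_0,K]$ is odd and $I$ is a
$k$-free interval in $(-\infty,0)$, with regular ends and of length at
most $\beta=\eps_0/K$, then
$\HH^I(\Phi^N_{k+1})\to\HH^I(\Phi^N_{k-1})$ is zero.
\end{Lemma}

\begin{proof}
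By Lemma \ref{lem:model} we can take $N=kl$, and we drop it from the
notation. Near the origin, $|W_k-\Phi_k|\leq f/2$, where
$$
f=C_1\sum_i\big(H(p_i)^2+|u_{i+1}-u_i|^4\big)
$$
and $C_1$ depends only on $W$ and $H$. For large $K$, the compact set
$\{f\leq6\beta\}$ lies in this region and in $O^k$. Let
$\chi\colon[0,\infty)\to[0,5\beta]$ be smooth and concave, equal to the
identity on $[0,4\beta]$ and constant on $[6\beta,\infty)$. Set
$\Phi^\pm=\Phi_k\pm\chi(f)$.

\emph{Step 1: $\HH^I(\Phi^+)\to\HH^I(\Phi^-)$ vanishes on
$\Z_k$-invariant classes.} Let $\Omega=\{f<4\beta\}$ and
$B=\{f\leq3\beta\}$. Extend $W_k$ from $\Omega$ to an invariant continuous
function $\Psi$ with $|\Psi-\Phi_k|\leq\chi(f)/2$. Then
$\Phi^-\leq\Psi\leq\Phi^+$, and both differences exceed $\beta$ outside
$B$. Hence
$$
\{\Phi^+<t_1\}\subset\{\Psi<t_0\}\cup\big(\{\Psi<t_1\}\cap\Omega\big),
\qquad \{\Psi<t_1\}\smallsetminus B\subset\{\Phi^-<t_0\}.
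$$
By excision, our map factors through
$\HH^I(W_k,\Omega)\to\HH^I(W_k\,|\,B)$, and Lemma \ref{lem:transfer}
applies.

\emph{Step 2: an estimate at critical points.} Let $\Gamma_t$,
$0\leq t\leq1$, be the linear homotopy from $\Phi_{k+1}$ to $\Phi^+$ or
from $\Phi^-$ to $\Phi_{k-1}$. We claim that $\p_t\Gamma_t<0$ at every
non-zero critical point of $\Gamma_t$.

Let $c_E>0$ be small and such that $E=0$ on $\{H\leq2c_E\}$. Set
$\mu=\min_iH(p_i)$. By \eqref{eq:HJ} and the bound $|\nabla H|^2=O(H)$,
$$
|\Phi_{k\pm1}-\Phi_k|\geq\tfrac12\min(\mu,c_E).
$$
This proves the claim if $\mu>10\beta$ and $K$ is large.

Assume that $\mu\leq10\beta$. The critical point equations say that the
end $p_i^+$ of each step is the beginning $p_{i+1}^-$ of the next one. As
long as $H(p_i)\leq c_E$, we have
$$
p_i^\pm=p_i\pm\tfrac12J_0\nabla F_{H/l}(p_i)
+O\big((1/k+H(p_i))\sqrt{H(p_i)}\big),
$$
with constants independent of $k$ and $E$. Here we use that $f$
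contributes only when $f\leq6\beta$, and then
$|u_{i+1}-u_i|=O(\sqrt{H(p_i)})$. The flow of $H$ preserves $H$.
Therefore $H(p_i^\pm)$ is comparable to $H(p_i)$, and
$$
H(p_i^+)=H(p_i^-)\big(1+O(1/k+H(p_i))\big).
$$
Note also that $p_i$ is near the origin whenever $p_i^-$ is. Start from
the index where the minimum $\mu\leq10\eps_0/k$ is attained. If $\eps_0$
is small, induction over the $kl$ steps gives $H(p_i)\leq C_2\mu$ for all
$i$. Hence $f\leq C_3k\mu^2\leq10C_3\eps_0\mu$, where $C_2$ and $C_3$ do
not depend on $E$, $k$ or $\eps_0$. If $\mu=0$, the critical point is the
origin. Otherwise $\chi(f)<\mu/2$ for small $\eps_0$, and the claim
follows.

\emph{Step 3: conclusion.} The function $\p_t\Gamma_t$ is bounded, and
$|\nabla\Gamma_t|\to\infty$ at infinity. By Step 2, for a large constant
$\lambda$ we have $\p_t\Gamma_t<\lambda|\nabla\Gamma_t|^2$ on the levels
$t_0$ and $t_1$. Thus the flow of $-\lambda\nabla\Gamma_t$ maps the pair
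of sublevel sets of $\Gamma_t$ into that of $\Gamma_{t'}$ for $t\leq t'$.
This gives the outer arrows in the sequence of equivariant maps
$$
\HH^I(\Phi_{k+1})\to\HH^I(\Phi^+)\to\HH^I(\Phi_k)\to\HH^I(\Phi^-)
\to\HH^I(\Phi_{k-1}).
$$
Along the first homotopy $\Gamma_t\geq\Phi_k$, so the flow from time $0$
to time $t$ shows that the first two arrows compose to the inclusion map.
Along the second $\Gamma_t\leq\Phi_k$, and the flow from time $t$ to time
$1$ shows the same for the last two arrows. All classes in the source are
invariant by Lemma \ref{lem:model}. By Step 1, the composition is zero.
\end{proof}

\subsection{Equivariant linking}

Call an odd $k\geq k_0$ \emph{good} if $[kA-b,kA)$ misses $\CS$. When $b$
is small, a number $A_i$ commensurable with $A$ has no multiples in these
intervals. For the other $A_i$, the numbers $kA$ are equidistributed
modulo $A_i$. Hence, for large $K$, at least $(1/2-b\sum_i1/A_i)K$
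integers $k<K$ are good. We now fix $b$, and with it $E$, so that
$$
1/2-b\textstyle\sum_i1/A_i>1/3+b/\eps_0 .
$$
Take a large even $K$ and then a large odd $N$. Put $X=(\R^{2d})^N$.

Let $X^+$ be the sum of the non-negative eigenspaces of $Q_N$, and let
$X^-$ be the sum of the negative eigenspaces of $D^2\Phi_K(0)$. The
Hessian $D^2\Phi_s(0)$ is non-decreasing in $s$ and equals $D^2Q_N$ at
$s=0$. Hence the equivariant projection $\Pi\colon X\to X/X^+$ is
injective on $X^-$.

The kernel of $D^2\Phi_s(0)$ is the fixed space of $d\phi_H^s(0)$. On
$V_0$ this flow is unipotent, and its fixed space is the same for all
$s>0$. So the index on $V_0^N$ does not change with $s\geq0$. On $V_1^N$
the index drops by at most $2\sum_j\lfloor K\theta_j\rfloor$. Thus the
cokernel of $\Pi|_{X^-}$ is a representation of the circle without fixed
vectors, of complex dimension $\jmath\leq K/3$.

Let $q$ be the quadratic form obtained from $\Phi_0$ by replacing $E$ with
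$\frac{3\pi}2|p|^2$. Then $\Phi_0\geq q-b/2$, and $q$ is positive definite
on $X^+$. As the rotation angle grows from $0$ to $3\pi$, it passes
through $2\pi$. Since $V_0\neq0$, the positive index of $q$ on $V_0^N$
therefore exceeds $\dim(X^+\cap V_0^N)$. Hence there is a fixed vector
$v_0\notin X^+$ such that $q$ is positive definite on $X^+\oplus\R v_0$.
We obtain
\begin{equation}
\label{eq:link}
\Phi_0\geq0\ \text{ on }X^+,\qquad
\Phi_0\geq-b/2\ \text{ on }X^+\oplus\R v_0 .
\end{equation}

Let $\Sigma$ be a sphere in $X^-$, so small that $\Phi_K<0$ on it. Choose
numbers
$$
-b<t_0<t_1<\ldots<t_\ell<0,\qquad t_0<-b/2,\quad t_\ell>\max_\Sigma\Phi_K ,
$$
which are regular values of $\Phi_s$ for all integers $0\leq s\leq K$,
with gaps at most $\eps_0/K$ and with $\ell\leq bK/\eps_0+2$. This is
possible by Sard's theorem. Set $X_i^s=\{\Phi_s<t_i\}$. For a space $Z$
with a circle action, write $Z[c]=Z\times_{S^1}S^{2c+1}$. Consider the map
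\begin{equation}
\label{eq:final}
\HH_*\big(X^K_\ell[\jmath],X^K_0[\jmath]\big)\longrightarrow
\HH_*\big(X^0_\ell[\jmath],X^0_0[\jmath]\big).
\end{equation}

\emph{The map \eqref{eq:final} is non-zero.} Let $\mathbb S$ be the sphere
of rays in $X/X^+$, and let $o\in\mathbb S$ be the ray of $\Pi v_0$. By
\eqref{eq:link}, $\Pi$ induces an equivariant map
$(X_\ell^0,X_0^0)\to(\mathbb S,\mathbb S\smallsetminus o)$. It sends
$\Sigma$ diffeomorphically onto a subsphere through the fixed point $o$.
The value of the equivariant Thom class of $o$ on the cycle
$\Sigma[\jmath]$ is the Euler number, over $\CP^\jmath$, of the normal
representation of this subsphere. This is a product of $\jmath$ non-zero
weights.

\emph{The map \eqref{eq:final} is zero.} Filter $X^s_\ell[\jmath]$,
relative to $X^s_0[\jmath]$, by the unions of the sets $X_i^s[c]$ with
$i+c\leq\mu$, where $\mu=1,\ldots,\ell+\jmath$. Since $\CP^c$ is obtained
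from $\CP^{c-1}$ by attaching one cell, the homology of the $\mu$th stage
relative to the previous one is
$$
\bigoplus_{i+c=\mu}\HH_{*-2c}\big(X^s_i,X^s_{i-1}\big),
$$
naturally in $s$. For a good $k$, the passage from $s=k+1$ to $s=k-1$ is
zero on these spaces by Lemma \ref{lem:zero}. So it lowers the filtration
of every homology class by at least one. By the choice of $b$, there are
more than $\ell+\jmath$ good integers $k<K$, and the composition vanishes.

This contradiction completes the proof of Theorem \ref{thm:deg}.

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Assume that (F) holds for some sufficiently small $r$. By Propositions
\ref{prop:short} and \ref{prop:nondeg}, there is an orbit $x$ satisfying
all hypotheses of Theorem \ref{thm:deg}. That theorem contradicts (F).

\subsection{Proof of Theorem \ref{thm:generic}}

Fix $\tau_*$. It suffices to find an open and dense subset of the open set
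of metrics with $\min a_m>1/\tau_*$. Let $C$ be as in Lemma
\ref{lem:bars}, and let $L$ be a large constant depending only on $C$,
$\tau_*$ and $n$. Set $T=\sum_ja_j$. We impose the following conditions.
\begin{itemize}
\item[(G1)] The function $a_1$ attains its maximum at a single point
$q_0$. At $q_0$, no two frequencies have a ratio $k/k'$ with
$1\leq k,k'\leq L$, the Hessian of $a_1$ is non-degenerate, and
$da_j\neq0$ for $j\geq2$.
\item[(G2)] If $(q,\xi,\tau)$ is a critical point of $S_0$ with
$\tau\leq L$ and $T(q)=T(q_0)$, then $q=q_0$.
\end{itemize}

Condition (G1) is open and dense, as one sees by perturbing $g$ near a
maximum of $a_1$. Under (G1), the critical points over $q_0$ with
$\tau\leq L$ are the iterates of the circle of frequency $a_1$. They are
non-degenerate modulo rotations: eliminating $\xi$ and $\tau$ near the
$j$th iterate reduces $S_0$ to $j/a_1(q)$. By compactness, (G1) and (G2)
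together are then open.

To see that (G2) is generic, use Darboux coordinates. The equation
$\p_qS_0=0$ reads $\int\p_qg(\dot\xi,\dot\xi)\,dt=0$. These are $n$
independent linear conditions on $\p_qg$, determined by the tensor
$\int\dot\xi\otimes\dot\xi\,dt$ up to a factor. Suppose that $\xi$
involves eigenspaces of complex dimensions $\mu_1,\ldots,\mu_s$. Then this
tensor depends on $\sum(2\mu_\alpha-1)-1$ parameters. The metrics on
$T_qM$ with these multiplicities and the required rational ratios have
codimension $\sum\mu_\alpha^2-1$, which is at least as large. Thus the
1-jets of $g$ admitting a critical point, with mode numbers at most $L$,
form a semi-algebraic set of codimension at least $n$. This set is
invariant under scaling of $g$, whereas the unnormalized $T$ is not. Hence
pairs of such jets with equal $T$ have codimension greater than $2n$, and
the multijet transversality theorem gives (G2).

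Assume now (G1) and (G2), and let (F) hold for a small $r$. There is a
unique orbit $x$ near the circle at $q_0$, with action $A$ close to one.
For $j\leq L$, the iterate $x^j$ is the only orbit near the $j$-fold
circle. It is non-degenerate, and
$i(x^j)=1+2\sum_\alpha(\lceil ja_\alpha(q_0)\rceil-1)$. This sequence
increases by at least $2$ at each step. Since $m\geq2$, we can fix $j$
with $C+3<j\leq C+\tau_*+5$ and $i(x^{j+1})\geq i(x^j)+4$.

By Dirichlet's theorem, there are arbitrarily large $k$ such that
$\operatorname{dist}(kA,A_i\Z)<1$ for all $i$, and $\lambda^k$ is as close
to one as we wish for all unit multipliers $\lambda$ of $x$. By Bott's
iteration formula, \cite{Bo}, the orbits $x^{k+j'}$ with
$1\leq j'\leq2j$ are then non-degenerate, and $i(x^{k+j'})-i(x^{j'})$ does
not depend on $j'$. So the class $\hat x^{k+j}$, of degree
$\mu=i(x^{k+j})+1$, is non-zero, while none of these orbits with
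$j'\neq j$ has local homology in degree $\mu\pm1$.

However, Lemma \ref{lem:bars} and the long exact sequences give an orbit
$y^{k'}$ with local homology in degree $\mu\pm1$ and
$$
0<|S(y^{k'})-(k+j)A|<C+1 .
$$
Here $y$ is one of finitely many orbits, with action $A_i$. For large $k$,
the closeness of both the actions and the indices forces
$\hat\imath(y)/A_i=\hat\imath(x)/A$. Furthermore, $1<k'A_i-kA<2jA$, and
hence $A_i<2jA+1$ by the choice of $k$. Thus $\hat\imath(y)$ is bounded in
terms of $C$, $\tau_*$ and $n$. By the Sturm bound, $y$ has period at most
$L$.

As $r\to0$, the ratio $\hat\imath(y)/A_i$ tends to $2T(q)$, where $q$ is
the base point of the limit of $y$. By (G2), $q=q_0$. So $y$ is an iterate
of $x$ when $r$ is small, and $y^{k'}=x^{k+j'}$ with $1\leq j'\leq2j$ and
$j'\neq j$. This contradiction proves the theorem.

\subsection{Concluding remarks}
\label{sec:remarks}

The two pinching conditions play different roles. Condition (P1) is
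reminiscent of the Ekeland--Lasry condition, \cite{EL}. It separates the
first modes from the second ones over all of $M$, which lets us express
$\p\mathsf z$ through the class $e$. Condition (P2) excludes low order
resonances in Proposition \ref{prop:nf} and keeps $\jmath$ below the
number of good iterates. We expect both conditions to be technical. The
conjecture remains open for metrics that are neither pinched nor generic.
It also remains open for general Morse--Bott symplectic extrema, where no
Lagrangian action is available.

\end{document}
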